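\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title[Concentration for several sets]{Sharp concentration for several sets and the role of sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a weighted Riemannian manifold with Ricci curvature at least one, two sets of given measures can be no farther apart than in Gaussian space. We determine when the same is true of three or more sets. The first part of the paper treats manifolds of nonnegative sectional curvature. There we prove a sharp Gaussian comparison for any number $q$ of sets, with arbitrary measures, and with mutual distances prescribed by an arbitrary Euclidean simplex. The second part shows that the hypothesis on sectional curvature is exactly the right one: the comparison for three sets, required of all measures of positive Bakry--\'Emery curvature on convex subsets, characterizes nonnegative sectional curvature. Under a Ricci bound alone, the separation distance of $q$ sets of equal measure is at most $\sqrt{2-2/q}$ times its Gaussian value, and this factor is optimal even for unweighted metrics on spheres. The proof of the comparison is variational and uses no regularity theory.
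\end{abstract}
\maketitle

\section{Introduction}\label{sec:int}

Concentration of measure is one of the main links between curvature and probability. In its simplest form it says that, in a positively curved space, two sets of substantial measure must be close to each other \cite{GM}. The sharp dimension-free statement follows from the isoperimetric inequality of Bakry and Ledoux \cite{BL}: among probability measures of weighted Ricci curvature at least one, the standard Gaussian allows the largest distance between two sets of given measures.

It is equally natural to ask how far apart $q$ sets can be placed simultaneously. The answer is recorded by Gromov's separation distance \cite{Gromov}, a basic invariant of metric measure geometry that is closely tied to higher eigenvalues of the Laplacian \cite{CGY,FS,GH,Shioya}. Much is now known about the infinitesimal form of this question, in which one minimizes the perimeter of a partition into $q$ cells. Milman and Neeman \cite{MN} solved it in Gaussian space, and sharp perimeter bounds under Ricci curvature assumptions have recently appeared \cite{LG,Syn}. For two sets one passes from perimeter to positive distance by enlarging a set and integrating. For three or more sets this step is not available, because cells that have been pulled apart no longer form a partition.

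In this paper we settle the question of whether the Gaussian comparison on manifolds extends to several sets at positive distance. The answer depends on a kind of curvature that plays no part for two sets. If the sectional curvature is nonnegative, the comparison holds for every $q$, without loss. If a single tangent plane is negatively curved, it fails for three sets and a suitable weight. If only a Ricci bound is assumed, the worst possible loss for $q$ sets of equal measure is exactly the factor
\[
\sqrt{2-2/q}.
\]
We prove the comparison by maximizing a hypothetical violation over the sets and over their pattern of distances at the same time. Optimality in the distances provides just the information needed to contradict a second order condition.

\subsection{Outline of the Paper}
Section~\ref{sec:res} contains the three main theorems and a review of related work. Section~\ref{sec:pre} lists the standard tools we use and proves several lemmas. The comparison theorem is proved in Section~\ref{sec:main}, the characterization of sectional curvature in Section~\ref{sec:conv}, and the result on Ricci curvature in Section~\ref{sec:ric}.

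\section{Statement and Discussion of Main Results}\label{sec:res}

\subsection{Definitions and Notation}
Throughout, $(M,g)$ is a complete connected smooth Riemannian manifold without boundary, with distance $d$. For subsets, $d(A,B)=\inf\{d(x,y):x\in A,\,y\in B\}$. A closed set $\Omega\subseteq M$ is \emph{convex} if any two of its points are joined by a minimizing geodesic of $M$ that lies in $\Omega$. In particular $M$ itself is convex.

\begin{defn}
Let $K>0$. A probability measure $\mu$ on $M$ is \emph{$K$-convex} if $d\mu=e^{-V}\mathbf 1_\Omega\,d\!\vol$, where $\Omega$ is convex with nonempty interior, $V$ is smooth near $\Omega$, and
\[
\Ric+\nabla^2V\geq Kg\quad\text{on }\Omega .
\]
\end{defn}

This is the curvature condition of Bakry and \'Emery \cite{BE}. For $q\geq2$ and $0<\kappa<1/q$, the \emph{separation distance} is
\[
\Sep_q(\mu;\kappa):=\sup\Big\{\min_{i\neq j}d(A_i,A_j):\ A_1,\dots,A_q\text{ Borel},\ \mu(A_i)\geq\kappa\text{ for all }i\Big\}.
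\]

We write $\gamma_m$ for the standard Gaussian measure on $\R^m$, $\varphi$ for its density, and $\Phi$ for the standard normal distribution function. Given a simplex with vertices $c_1,\dots,c_q\in\R^{q-1}$, its outer normal cone at $c_i$ is
\[
N_i:=\{y\in\R^{q-1}:\ \ip{y-c_i}{c_j-c_i}\leq0\text{ for all }j\}.
\]
The distance between $N_i$ and $N_j$ is $|c_i-c_j|$. For the regular simplex with edge length $s$ centered at the origin, each cone has Gaussian measure
\[
\Psi_q(s):=\mathbb P\Big(Z_1-\max_{2\leq j\leq q}Z_j\geq s/\sqrt2\Big),
\]
where the $Z_j$ are independent standard normal variables. The function $\Psi_q$ decreases strictly from $1/q$ to $0$ on $[0,\infty)$. We denote its inverse by $s_q(\kappa)$.

\subsection{Comparison Theorem under Nonnegative Sectional Curvature}
Our first result bounds the measures of all $q$ sets at once by those of a Gaussian configuration with the prescribed distances.

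\begin{thm}[Comparison]\label{thm:main}
Suppose that $M$ has nonnegative sectional curvature and that $\mu$ is $K$-convex. Let $q\geq2$.
\begin{enumerate}[\upshape(a)]
\item Let $c_1,\dots,c_q\in\R^{q-1}$ be affinely independent. If $A_1,\dots,A_q$ are Borel sets of positive measure with $\sqrt K\,d(A_i,A_j)\geq|c_i-c_j|$ for all $i\neq j$, then there is $z\in\R^{q-1}$ such that
\[
\mu(A_i)\leq\gamma_{q-1}(N_i+z)\quad\text{for every }i .
\]
\item For every $0<\kappa<1/q$,
\begin{equation}\label{eq:sep}
\sqrt K\,\Sep_q(\mu;\kappa)\leq s_q(\kappa).
\end{equation}
\end{enumerate}
\end{thm}

Both parts are sharp, since the translated cones themselves satisfy the hypotheses with $\mu=\gamma_{q-1}$ and $K=1$. In particular $s_q(\kappa)$ is the separation distance of Gaussian space in dimension at least $q-1$. This flat case is a by-product for which we claim no priority. Our contribution is the comparison on curved spaces, together with the next two theorems.

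\medskip
\noindent{\bf Remark:} No relation between $q$ and $\dim M$ is assumed. The theorem applies, for example, to compact semisimple Lie groups with bi-invariant metrics and to symmetric spaces of compact type. Note also that $q\Psi_q(s)$ is the probability that the two largest of $Z_1,\dots,Z_q$ differ by at least $s/\sqrt2$. This gap, multiplied by $\sqrt{2\log q}$, is asymptotically standard exponential \cite{LLR}. Hence, for fixed $a\in(0,1)$,
\[
s_q(a/q)=(1+o(1))\,\frac{\log(1/a)}{\sqrt{\log q}}\qquad\text{as }q\to\infty .
\]
The bound \eqref{eq:triv} below, which comes from the Bakry--Ledoux inequality, is asymptotically $\sqrt2$ times larger.

\subsection{A Characterization of Sectional Curvature}
The hypothesis on $M$ in Theorem~\ref{thm:main} cannot be weakened at even one point.

\begin{thm}[Characterization]\label{thm:conv}
The following are equivalent.
\begin{enumerate}[\upshape(a)]
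\item $M$ has nonnegative sectional curvature.
\item Inequality \eqref{eq:sep} holds for all $K>0$, all $K$-convex measures $\mu$ on $M$, all $q\geq2$ and all $0<\kappa<1/q$.
\item The statement in {\upshape(b)} holds for $q=3$.
\end{enumerate}
\end{thm}

\subsection{The Optimal Constant under a Ricci Bound}
Our last result measures exactly what is lost without the hypothesis on sectional curvature. Part (a) is a short consequence of \cite{BL}; the point is part (b).

\begin{thm}[Ricci curvature alone]\label{thm:ric}
Let $q\geq2$.
\begin{enumerate}[\upshape(a)]
\item For every $M$, every $K$-convex $\mu$ and every $0<\kappa<1/q$,
\[
\sqrt K\,\Sep_q(\mu;\kappa)\leq\sqrt{2-2/q}\;s_q(\kappa).
\]
\item For every $C<\sqrt{2-2/q}$ there are $\kappa\in(0,1/q)$ and a smooth metric $g$ on a sphere, with $\Ric\geq g$, whose normalized volume $\mu$ satisfies $\Sep_q(\mu;\kappa)>C\,s_q(\kappa)$.
\end{enumerate}
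\end{thm}

\subsection{Discussion}
We now place these results in context and indicate the origin of the techniques.

\subsubsection{Concentration for several sets}
Chung, Grigor'yan and Yau \cite{CGY} bounded the mutual distance of several sets in terms of higher eigenvalues. Funano and Shioya \cite{FS} studied separation distances under nonnegative Bakry--\'Emery curvature. Gozlan and Herry \cite{GH} proved exponential concentration inequalities for several sets and asked for Gaussian versions. These works do not identify sharp constants. Our bounds are in terms of curvature, and we do not address the spectral formulation in \cite{GH}.

\subsubsection{Multi-bubble problems}
The closest earlier results are the Gaussian multi-bubble theorem \cite{MN}, its version for three cells with unequal weights \cite{Qin}, and the inequalities for partitions under Ricci bounds in \cite{LG,Syn}. All of them concern perimeter, which corresponds to vanishing distances. Theorem~\ref{thm:ric}(b) shows that Ricci curvature does not suffice for the comparison at positive distance. Our argument follows \cite{MN} in comparing with the model by a maximum principle, using variations that move each interface at constant normal speed.

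\subsubsection{Transport and curvature}
Separation distances do not increase under measure preserving $1$-Lipschitz maps. On $\R^n$, Caffarelli's theorem \cite{Caf} therefore reduces $K$-convex measures to Gaussian ones. On manifolds there are obstructions to such maps \cite{Aryan,DM}, and we construct none. Other characterizations of nonnegative sectional curvature, by means of optimal transport, are given in \cite{LV,KM,ARS}.

\subsubsection{Techniques}
We replace indicators by products of smooth cutoffs, and use the sign of their mixed derivatives to compare two Gram matrices entry by entry. This is the mechanism of Slepian's lemma \cite{Slepian} and its quantitative versions; see \cite[Lemma~2.2]{BDN} for a proof with product cutoffs. Here the first Gram matrix consists of gradients of Kantorovich potentials. Such potentials, with their transport rays, are the basis of Klartag's approach to Riemannian isoperimetry \cite{Klartag}. The application of Toponogov's theorem to two transport geodesics with a common starting point occurs in \cite[Theorem~A.8]{LV}.

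\subsubsection{Open questions}
We do not characterize the cases of equality in Theorem~\ref{thm:main}. We also do not know whether, for sectional curvature at least one, Gaussian space can be replaced by the round sphere of the same dimension. Finally, our method says nothing sharp about patterns of distances that are not Euclidean.

\section{Preliminary Results}\label{sec:pre}

\subsection{Standard tools}
We use the following published results.

\begin{enumerate}[(T1)]
\item \emph{Gradient contraction.} Let $\mu$ be $1$-convex with support $\Omega$. The estimates of \cite{CMS} apply along geodesics in $\Omega$, and $\partial\Omega$ is a null set, so $(\Omega,d,\mu)$ is an $\mathrm{RCD}(1,\infty)$ space. Its heat semigroup $P_t$ satisfies $\mathrm{Lip}(P_tu)\leq e^{-t}\,\mathrm{Lip}(u)$ \cite{BE,AGS}. We need this only for compact $\Omega$. In that case Lipschitz functions $f,u$ lie in the domain of the Dirichlet form, and
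\[
\lim_{t\downarrow0}\frac1t\int f\,(u-P_tu)\,d\mu=\int\ip{\nabla f}{\nabla u}\,d\mu .
\]

\item \emph{Bakry--Ledoux inequality} \cite{BL,AM}. If $\mu$ is $1$-convex, the open $r$-neighborhood of a Borel set $A$ has measure at least $\Phi(\Phi^{-1}(\mu(A))+r)$.

\item \emph{Kantorovich--Rubinstein duality} \cite[Chapter~5]{Villani}. Let $\sigma,\sigma'$ be finite measures of equal mass on a compact metric space. If $u$ maximizes $\int u\,d(\sigma-\sigma')$ among $1$-Lipschitz functions, then some coupling of $\sigma$ and $\sigma'$ is concentrated on $\{(x,x'):u(x)-u(x')=d(x,x')\}$.

\item \emph{Toponogov's theorem} \cite{CE}. If $M$ has nonnegative sectional curvature, and $w,w'\in T_xM$ are the initial velocities of minimizing geodesics defined on $[0,1]$, then $d(\exp_xw,\exp_xw')\leq|w-w'|$.

\item \emph{Convex exhaustion} \cite{CG}. If $M$ has nonnegative sectional curvature, every compact set is contained in a compact totally convex set, that is, one which contains every geodesic segment joining two of its points.
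\end{enumerate}

\subsection{The Gaussian model}
For $c=(c_1,\dots,c_q)\in(\R^m)^q$, $\pi\in[0,\infty)^q$ and $p\in\R^q$, define
\[
h(\pi,c):=\int_{\R^m}\min_i\pi_i\varphi(y+c_i)\,dy,
\qquad
\Theta(p,c):=\min_{\pi\in\Delta}\big(\pi\cdot p-h(\pi,c)\big),
\]
where $\Delta$ is the set of probability vectors. The function $h$ is continuous, and it is concave and homogeneous of degree one in $\pi$. It is unchanged by rigid motions of $c$ and by embedding $\R^m$ in a larger space. As Lemma~\ref{lem:der} will show, $\Theta$ is the amount by which $p$ exceeds the measures of a Gaussian configuration of cones.

The first lemma supplies the boundary cases for an induction on $q$.

\begin{lem}\label{lem:basic}
\begin{enumerate}[\upshape(a)]
\item $\Theta$ is continuous, and nondecreasing in each $p_i$. If $q=1$ then $\Theta=p_1-1$. If $q\geq2$ then $\Theta\leq\min_ip_i$.
\item Partition the indices into blocks on each of which $c_i$ is constant. Let $\bar c$ list these constant values and let $\bar p$ list the block sums of $p$. If $\Theta(\bar p,\bar c)\leq0$, then $\Theta(p,c)\leq0$.
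\item Let $q\geq2$, and obtain $p',c'$ by deleting the $i$th entries of $p,c$. If $p_i>0$ and $\Theta(p',c')\leq0$, then $\Theta(p,c)<p_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate, since for $q\geq2$ the function $h$ vanishes whenever some $\pi_i=0$. For (b), take $\bar\pi$ with $\bar\pi\cdot\bar p\leq h(\bar\pi,\bar c)$ and give each index the weight of its block. Neither side of the inequality changes, and we may normalize by homogeneity.

For (c), take a probability vector $\pi'$ with $\pi'\cdot p'\leq h(\pi',c')$. Put $\pi_i=1-s$ and $\pi_j=s\pi'_j$ for $j\neq i$. Monotone convergence gives $h(\pi,c)/s\to h(\pi',c')$ as $s\downarrow0$. Thus $\pi\cdot p-h(\pi,c)\leq p_i-sp_i+o(s)$.
\end{proof}

The \emph{Laplacian} with symmetric weights $\ell_{ij}$ is the matrix $L$ given by $(L\xi)_i=\sum_{j\neq i}\ell_{ij}(\xi_i-\xi_j)$. It acts coordinatewise on $q$-tuples of vectors, and $L^+$ denotes its Moore--Penrose inverse.

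For $q\geq2$, affinely independent $c$, and $\pi$ with positive entries, set
\begin{gather*}
\psi(y):=\min_i\pi_i\varphi(y+c_i),\qquad D_i:=\{y:\psi(y)=\pi_i\varphi(y+c_i)\},\\
v_i:=\gamma_m(D_i+c_i),\qquad
\ell_{ij}:=\frac1{|c_i-c_j|}\int_{D_i\cap D_j}\psi\,d\mathcal H^{m-1},
\end{gather*}
and let $L$ be the Laplacian with these weights. The cell $D_i$ is the set where the $i$th of the affine functions
\begin{equation}\label{eq:aff}
y\mapsto\ip y{c_i}+\tfrac12|c_i|^2-\log\pi_i
\end{equation}
is the largest. By affine independence, every $\ell_{ij}$ is positive.

\begin{lem}\label{lem:der}
Suppose that $q\geq2$, that $c$ is affinely independent, and that $\Theta(p,c)<\min_ip_i$. Then the minimizer $\pi$ in the definition of $\Theta$ is unique and has positive entries, $\Theta$ is smooth near $(p,c)$, and
\[
v_i=p_i-\Theta,\qquad\nabla_p\Theta=\pi,\qquad\nabla_{c_i}\Theta=(Lc)_i .
\]
Moreover, if $\dot p\in\R^q$ satisfies $\pi\cdot\dot p=0$ and $\zeta_i:=\pi_i\dot p_i$, then
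\[
\nabla_p^2\Theta\,[\dot p,\dot p]=-\ip\zeta{L^+\zeta}.
\]
\end{lem}

\begin{proof}
Each $v_i$ is an orthant probability of a nondegenerate Gaussian vector whose mean and covariance depend smoothly on $(\pi,c)$. Hence $h=\sum_i\pi_iv_i$ is smooth for positive $\pi$. Differentiating under the integral defining $h$ and using the divergence theorem, we get
\[
\partial_{\pi_i}h=v_i,\qquad
\nabla_{c_i}h=\pi_i\int_{D_i}\nabla\varphi(y+c_i)\,dy=\sum_{j\neq i}\ell_{ij}(c_j-c_i)=-(Lc)_i .
\]
By \eqref{eq:aff}, increasing $\pi_j$ moves the facet $D_i\cap D_j$ of $D_i$ outward with speed $1/(\pi_j|c_i-c_j|)$. So $\pi_i\pi_j\,\partial_{\pi_j}v_i=\ell_{ij}$ for $j\neq i$. Since $v_i$ is homogeneous of degree zero in $\pi$, it follows that
\[
\pi_i\pi_j\,\partial_{\pi_i}\partial_{\pi_j}h=-L_{ij}\quad\text{for all }i,j .
\]
The kernel of $L$ consists of the constant vectors. Therefore the convex function $\pi\mapsto\pi\cdot p-h(\pi,c)$ has positive definite Hessian along the relative interior of $\Delta$. On the boundary of $\Delta$ it is at least $\min_ip_i$. The minimizer is thus interior and unique, and it depends smoothly on $(p,c)$ by the implicit function theorem.

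At the minimizer $p_i-v_i$ does not depend on $i$, and its $\pi$-average is $\Theta$. The first derivatives of $\Theta$ follow from the envelope theorem. Writing variations of $\pi$ as $(\pi_i\xi_i)_i$, we have
\[
\nabla_p^2\Theta\,[\dot p,\dot p]=\min_{\pi\cdot\xi=0}\big(2\ip\zeta\xi+\ip\xi{L\xi}\big).
\]
As $\sum_i\zeta_i=0$, adding a constant to $\xi$ does not change the expression being minimized. The constraint can therefore be dropped, and the minimum is $-\ip\zeta{L^+\zeta}$.
\end{proof}

We will need a lower bound on $L$ that survives when the simplex flattens.

\begin{lem}\label{lem:gap}
Let $c$ be affinely independent and let $\pi\in\Delta$ have positive entries. If $|c_i|\leq1/\delta$ and $v_i\geq\delta$ for all $i$, then
\[
\ip\xi{L\xi}\geq\lambda\max_{i,j}(\xi_i-\xi_j)^2\quad\text{for all }\xi\in\R^q,
\]
where $\lambda>0$ depends only on $\delta,m,q$. In particular $\|L^+\|\leq q/\lambda$.
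\end{lem}

\begin{proof}
All bounds in this proof depend only on $\delta,m,q$. Choose a centered ball $B$ with $\gamma_m(B+c_i)\geq1-\delta/2$ for all $i$. Each $D_i\cap B$ then has volume at least $\delta/2$. The function $\log\psi$ has bounded Lipschitz constant on $B$. It is bounded below on $D_i\cap B$ for an index $i$ with $\pi_i\geq1/q$, and hence on all of $B$.

Let $I$ be a nonempty proper set of indices. The relative isoperimetric inequality in $B$, applied to $\bigcup_{i\in I}D_i$, now gives a positive lower bound for $\sum_{i\in I,\,j\notin I}\ell_{ij}$. Choose $I$ by cutting the ordered values of $\xi$ at their largest gap, which is at least $1/q$ times their range. Since $\ip\xi{L\xi}=\sum_{i<j}\ell_{ij}(\xi_i-\xi_j)^2$, the first assertion follows. The second holds because $|\xi|^2\leq q\max_{i,j}(\xi_i-\xi_j)^2$ when $\sum_i\xi_i=0$.
\end{proof}

\begin{lem}\label{lem:rad}
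Let $R=s_q(\kappa)\sqrt{(q-1)/(2q)}$ be the circumradius of the regular simplex with edge length $s_q(\kappa)$. Then
\[
\Phi^{-1}(1/q)-\Phi^{-1}(\kappa)\leq R\leq\sqrt{2\log(1/\kappa)} .
\]
\end{lem}

\begin{proof}
Center the simplex at the origin, so that $\gamma_{q-1}(N_1)=\kappa$. The set $N_1$ is the translate by $c_1$ of a cone of measure $1/q$. By the Neyman--Pearson lemma, among sets of a given Gaussian measure a half-space loses the most under a given translation. Thus $\kappa\geq\Phi(\Phi^{-1}(1/q)-R)$. Next, summing the inequalities that define $N_1$ shows that $N_1\subseteq\{y:\ip y{c_1}\geq R^2\}$. Hence $\kappa\leq e^{-R^2/2}$.
\end{proof}

\subsection{A volume estimate}
The following lemma takes the place of regularity theory. It says that a set which is almost supported at each of its points in $k$ transversal directions is thin in $k$ dimensions.

\begin{lem}\label{lem:thin}
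Let $\Omega\subseteq M$ be compact, $\tau\in(0,1)$, $\eps>0$ and $k\in\{1,2\}$. Let $E\subseteq\Omega$ be a Borel set carrying Borel unit vector fields $\nu_1,\dots,\nu_k$, with $|\ip{\nu_1}{\nu_2}|\leq1-\tau$ if $k=2$. Suppose that
\begin{equation}\label{eq:supp}
\ip{\nu_l(x)}w\geq-|w|^2/\tau-2\eps,\qquad1\leq l\leq k,
\end{equation}
whenever $x\in E$ and $t\mapsto\exp_x(tw)$, $0\leq t\leq1$, is a minimizing geodesic ending in $E$. Then $\vol(E)\leq C\eps^k$, where $C$ depends only on $M$, $\Omega$ and $\tau$.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the compact set of tuples $(x,\nu_1,\dots,\nu_k)$ with $x\in\Omega$ and with unit vectors at $x$ that obey the stated angle condition. Fix $(x^0,\nu^0)\in\mathcal Z$, use normal coordinates at $x^0$, and put $\beta=\sqrt\tau/8$. There is a small neighborhood $\mathcal U$ of $(x^0,\nu^0)$ with the following property. If $(x,\nu)$ and $(\tilde x,\tilde\nu)$ lie in $\mathcal U$, $w=\exp_x^{-1}\tilde x$, and $y=\tilde x-x$ is the coordinate difference, then
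\[
|\ip{\nu_l}w-\nu_l^0\cdot y|\leq\beta|y|\qquad\text{and}\qquad|w|^2/\tau\leq\beta|y| .
\]

Let $E_{\mathcal U}=\{x\in E:(x,\nu(x))\in\mathcal U\}$. For $x,\tilde x\in E_{\mathcal U}$, apply \eqref{eq:supp} at both points to obtain
\[
|\nu_l^0\cdot y|\leq2\beta|y|+2\eps .
\]
If $y$ lies in the span $W$ of the $\nu_l^0$, then $\tau|y|^2\leq\sum_l(\nu_l^0\cdot y)^2$, and hence $|y|\leq5\eps/\sqrt\tau$. So every translate of the $k$-plane $W$ meets $E_{\mathcal U}$ in a set of diameter at most $5\eps/\sqrt\tau$. Fubini's theorem gives $\vol(E_{\mathcal U})\leq C_{\mathcal U}\eps^k$. Finally, cover $\mathcal Z$ by finitely many such neighborhoods; they do not depend on $E$ or $\eps$.
\end{proof}

\section{Proof of the Comparison Theorem}\label{sec:main}

Replacing $g$ by $Kg$, we assume that $K=1$. We prove the following statement, which allows degenerate configurations and is therefore suited to induction.

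\begin{prop}\label{prop:main}
Let $M$ have nonnegative sectional curvature and let $\mu$ be $1$-convex. Let $A_1,\dots,A_q$ be pairwise disjoint Borel sets, and let $c_1,\dots,c_q$ be points of a Euclidean space with $d(A_i,A_j)\geq|c_i-c_j|$ for $i\neq j$. Then
\[
\Theta\big((\mu(A_i))_i,\,c\big)\leq0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prop:main}]
(a) With $p_i=\mu(A_i)$ we have $\Theta(p,c)\leq0<\min_ip_i$. Lemma~\ref{lem:der} gives $p_i\leq\gamma_{q-1}(D_i+c_i)$ for all $i$. Let $z$ be the point at which the $q$ functions \eqref{eq:aff} agree. Then $D_i=z+(N_i-c_i)$, so $D_i+c_i=N_i+z$.

(b) Suppose that $q$ sets of measure at least $\kappa$ have mutual distances at least $s>0$. Apply (a) to the centered regular simplex with edge length $s$. The convex cones $N_i-c_i$ cover $\R^{q-1}$, so $z\in N_i-c_i$ for some $i$. For this index $N_i+z\subseteq N_i$. Hence $\kappa\leq\Psi_q(s)$, that is, $s\leq s_q(\kappa)$.
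\end{proof}

The rest of this section proves Proposition~\ref{prop:main}. We may assume that $A_i\subseteq\Omega$. We may also assume that $\Omega$ is compact: intersect it with large compact totally convex sets from (T5), renormalize $\mu$, and use the continuity of $\Theta$.

We argue by induction on $q$. The case $q=1$ is trivial. Let $q\geq2$, suppose that the proposition holds for fewer sets, and suppose that it fails for sets $A_i$ with measures $p_i^0$ and for points $c_i^0$, which we place in $\R^q$. By Lemma~\ref{lem:basic}(a),(b) and the induction hypothesis, the $p_i^0$ are positive and the $c_i^0$ are distinct. By continuity we can fix $\rho\in(0,1)$ and $\theta>0$ with
\begin{equation}\label{eq:viol}
\Theta(p^0,\rho^2c^0)>\theta .
\end{equation}

\subsection{A variational problem}
We use two small parameters $0<\eps<\eta<1$. The first smooths the sets and the second keeps the simplex nondegenerate. Constants denoted by $C$ depend on neither parameter. Constants denoted by $C_\eta$ may depend on $\eta$ but not on $\eps$.

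Let $e_1,\dots,e_q$ be the standard basis of $\R^q$. For $b\in(\R^q)^q$ put
\[
\hat b_i:=(b_i,\eta e_i)\in\R^{2q},\qquad d_{ij}:=|\hat b_i-\hat b_j|,\qquad n_{ij}:=(\hat b_i-\hat b_j)/d_{ij}.
\]
The points $\hat b_i$ are always affinely independent. Let $u=(u_{ij})_{i\neq j}$ be any family of $1$-Lipschitz functions on $\Omega$ with $u_{ji}=-u_{ij}$. The sets
\[
S_i:=\{x\in\Omega:\ u_{ij}(x)\geq d_{ij}/2\text{ for all }j\neq i\}
\]
then satisfy
\begin{equation}\label{eq:S}
d(S_i,S_j)\geq d_{ij}>0 .
\end{equation}
Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
G_i:=\prod_{j\neq i}\chi\Big(\frac{u_{ij}-d_{ij}/2}{\eps}\Big),\qquad
p_i:=\int G_i\,d\mu\leq\mu(S_i),\qquad
J(u,b):=\Theta(p,\rho\hat b).
\]

\begin{lem}\label{lem:max}
There are $\eta_0,\delta\in(0,1)$ such that, for $0<\eps<\eta<\eta_0$, the functional $J$ attains its maximum, and every maximizer satisfies
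\[
\delta\leq|b_i-b_j|\leq d_{ij}\leq\diam\Omega\quad(i\neq j),\qquad p_i-J\geq\delta\quad\text{for all }i .
\]
\end{lem}

\begin{proof}
First take $b=\rho c^0$, and $u_{ij}=d(\cdot,A_j)-|c_i^0-c_j^0|/2$ for $i<j$. Then $u_{ij}\geq|c_i^0-c_j^0|/2$ on $A_i$ for all $j\neq i$. For small $\eta$ this gives $G_i=1$ on $A_i$, so $J>\theta$ by \eqref{eq:viol}.

Whenever $J\geq\theta$, Lemma~\ref{lem:basic}(a) gives $p_i\geq\theta$, so every $S_i$ is nonempty. Consequently $d_{ij}\leq\diam\Omega$. Also $|u_{ij}|\leq\diam\Omega$, because $u_{ij}$ changes sign. A common translation of the $b_i$ does not affect $J$, so we may take $b_1=0$. The Arzel\`a--Ascoli theorem now yields a maximizer.

For the lower bounds, consider any sequence of maximizers with $\eta\to0$ and $b_1=0$. Pass to a subsequence along which $p\to p^*$ and $b\to b^*$. Then $J\to\Theta(p^*,\rho b^*)\geq\theta$. It suffices to show that the $b_i^*$ are distinct and that $\Theta(p^*,\rho b^*)<\min_ip_i^*$. Since $\rho<1$, far enough along the sequence we have
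\begin{equation}\label{eq:lim}
d(S_i,S_j)\geq\rho|b_i^*-b_j^*|\quad\text{for all }i\neq j .
\end{equation}

Suppose that some of the $b_i^*$ coincide. Merge the corresponding sets $S_i$, and apply the induction hypothesis using \eqref{eq:lim}. Since $p_i\leq\mu(S_i)$, we may pass to the limit and apply Lemma~\ref{lem:basic}(b). This gives $\Theta(p^*,\rho b^*)\leq0$, a contradiction.

Now fix $i$ and apply the induction hypothesis in the same way to the sets $S_j$ with $j\neq i$. In the limit we obtain the hypothesis of Lemma~\ref{lem:basic}(c). Thus $\Theta(p^*,\rho b^*)<p_i^*$.
\end{proof}

From now on $(u,b)$ is a maximizer with $b_1=0$. Let $\pi$ and $L$ be given by Lemma~\ref{lem:der} at the point $(p,\rho\hat b)$. There $v_i=p_i-J\geq\delta$ and $|\rho\hat b_i|\leq\diam\Omega+1$. Hence Lemma~\ref{lem:gap} holds with a constant $\lambda>0$ independent of $\eta$ and $\eps$.

\subsection{Variation of the functions}
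Regard $G_i$ as a function of the variables $(u_{ij})_{j\neq i}$. Write $G_{i,j}$ and $G_{i,jk}$ for its first and second partial derivatives, evaluated at $u(x)$. These are Lipschitz functions on $\Omega$, and
\[
0\leq G_{i,j}\leq C/\eps,\qquad0\leq G_{i,jk}\leq C/\eps^2\quad(j\neq k).
\]
Let $E_{ij}:=\{G_{i,j}>0\}$. Then $E_{ij}\subseteq S_i$, and $d_{ij}/2\leq u_{ij}\leq d_{ij}/2+\eps$ on $E_{ij}$. Since $\chi$ and $\chi'$ are nonnegative, $\chi'$ vanishes at the zeros of $\chi$, and $\chi''$ vanishes at the zeros of $\chi'$. Therefore
\begin{equation}\label{eq:G2}
\{G_{i,jk}\neq0\}\subseteq E_{ij}\cap E_{ik}\quad\text{for all }j,k\neq i,\text{ including }j=k .
\end{equation}

Let $f$ be $1$-Lipschitz. For $0\leq s\leq1$ we may replace $u_{ij}$ by $(1-s)u_{ij}+sf$, changing $u_{ji}$ accordingly. Since $\nabla_p\Theta=\pi$, maximality gives
\begin{equation}\label{eq:first}
\int(f-u_{ij})\,(\pi_iG_{i,j}-\pi_jG_{j,i})\,d\mu\leq0 .
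\end{equation}
Taking $f=u_{ij}\pm1$ shows that the measures $\sigma_{ij}:=\pi_iG_{i,j}\,\mu$ and $\sigma_{ji}$ have the same mass. We denote it by $a_{ij}=a_{ji}$ and put
\[
T:=\sum_{i<j}a_{ij}d_{ij}.
\]

By \eqref{eq:first} and (T3), almost every $x\in E_{ij}$ has a \emph{partner} $x'\in S_j$ with
\[
r:=d(x,x')=u_{ij}(x)-u_{ij}(x')\in[d_{ij},\,d_{ij}+2\eps].
\]
Remove a Borel null set from each $E_{ij}$, so that every remaining point has a partner, lies in the interior of $\Omega$, and is a point of differentiability of $u_{ij}$. Then \eqref{eq:G2} holds up to null sets. The function $u_{ij}$ decreases at unit rate along a minimizing geodesic in $\Omega$ from $x$ to $x'$. Hence, on $E_{ij}$,
\begin{equation}\label{eq:grad}
|\nabla u_{ij}(x)|=1\qquad\text{and}\qquad x'=\exp_x(-r\nabla u_{ij}(x)).
\end{equation}

Suppose that $w\in T_xM$ generates a minimizing geodesic from $x\in E_{ij}$ to a point of $S_i$. By \eqref{eq:S} and (T4),
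\[
d_{ij}^2\leq d(\exp_xw,x')^2\leq|w|^2+r^2+2r\ip{\nabla u_{ij}(x)}w .
\]
Since $r\geq\delta$ and $(r^2-d_{ij}^2)/(2r)\leq r-d_{ij}\leq2\eps$, we obtain
\begin{equation}\label{eq:ball}
\ip{\nabla u_{ij}(x)}w\geq-|w|^2/\delta-2\eps .
\end{equation}
The density of $\mu$ is bounded, so Lemma~\ref{lem:thin} with $k=1$ gives $\mu(E_{ij})\leq C\eps$. It follows that
\begin{equation}\label{eq:flux}
a_{ij}\leq C .
\end{equation}

\subsection{The curvature inequality}
Define
\[
H:=\sum_i\pi_i\sum_{j,k\neq i}\ip{n_{ij}}{n_{ik}}\int G_{i,jk}\,d\mu .
\]
The next lemma combines the two curvature assumptions.

\begin{lem}\label{lem:curv}
For fixed $\eta$ and all sufficiently small $\eps$, we have $T\leq H+C_\eta\eps$.
\end{lem}

\begin{proof}
By (T1) the function $f=e^tP_tu_{ij}$ is $1$-Lipschitz. Insert it in \eqref{eq:first}, divide by $t$, and let $t\downarrow0$. With $F_{ij}:=\pi_iG_{i,j}-\pi_jG_{j,i}$, the result is
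\[
\int u_{ij}F_{ij}\,d\mu\leq\int\ip{\nabla u_{ij}}{\nabla F_{ij}}\,d\mu .
\]
The left side equals $\int u_{ij}\,d\sigma_{ij}+\int u_{ji}\,d\sigma_{ji}$, which is at least $a_{ij}d_{ij}$. Sum over $i<j$ and use $\nabla G_{i,j}=\sum_{k\neq i}G_{i,jk}\nabla u_{ik}$ to get
\begin{equation}\label{eq:T}
T\leq\sum_i\pi_i\sum_{j,k\neq i}\int G_{i,jk}\,\ip{\nabla u_{ij}}{\nabla u_{ik}}\,d\mu .
\end{equation}
We compare the right side with $H$ term by term. The terms with $j=k$ agree, by \eqref{eq:G2} and \eqref{eq:grad}.

Let $j\neq k$ and $x\in E_{ij}\cap E_{ik}$. The point $x$ has partners in $S_j$ and $S_k$, at distances $r_j$ and $r_k$ say. By \eqref{eq:S} these partners are at least $d_{jk}$ apart. So (T4) and \eqref{eq:grad} yield
\begin{equation}\label{eq:angle}
\begin{aligned}
\ip{\nabla u_{ij}(x)}{\nabla u_{ik}(x)}
&\leq\frac{r_j^2+r_k^2-d_{jk}^2}{2r_jr_k}\\
&\leq\frac{d_{ij}^2+d_{ik}^2-d_{jk}^2}{2d_{ij}d_{ik}}+C\eps
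=\ip{n_{ij}}{n_{ik}}+C\eps .
\end{aligned}
\end{equation}
Let $B$ be the set of $x\in E_{ij}\cap E_{ik}$ at which $\ip{\nabla u_{ij}}{\nabla u_{ik}}>\ip{n_{ij}}{n_{ik}}$. Since $0\leq G_{i,jk}\leq C/\eps^2$, the $(i,j,k)$ term of \eqref{eq:T} exceeds that of $H$ by at most $C\mu(B)/\eps$.

It remains to show that $\mu(B)\leq C_\eta\eps^2$. The triangle with vertices $\hat b_i,\hat b_j,\hat b_k$ projects onto an equilateral triangle of side $\sqrt2\,\eta$. Comparing areas gives
\[
1-\ip{n_{ij}}{n_{ik}}^2\geq3\eta^4/(\diam\Omega)^4 .
\]
Together with \eqref{eq:angle}, this provides $\tau=\tau(\eta)\in(0,\delta)$ such that $|\ip{\nabla u_{ij}}{\nabla u_{ik}}|\leq1-\tau$ on $B$ for all small $\eps$. By \eqref{eq:ball}, Lemma~\ref{lem:thin} applies to $B$ with the two vector fields $\nabla u_{ij}$ and $\nabla u_{ik}$, and gives the required bound.
\end{proof}

\subsection{Variation of the distances and conclusion}
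Let $Q$ be the Laplacian with weights $a_{ij}/d_{ij}$. Its entries are bounded by $C$, by \eqref{eq:flux} and Lemma~\ref{lem:max}.

We first differentiate $J$ in $b_i$, keeping $u$ fixed. The vector $p$ depends on $b$ only through the numbers $d_{ij}=d_{ji}$, and
\[
\pi\cdot\frac{\partial p}{\partial d_{ij}}=-\frac{a_{ij}+a_{ji}}2=-a_{ij},
\qquad
\nabla_{b_i}d_{ij}=\frac{b_i-b_j}{d_{ij}} .
\]
So the first argument of $\Theta$ contributes $-(Qb)_i$ to $\nabla_{b_i}J$. By Lemma~\ref{lem:der} the second argument contributes $\rho^2(Lb)_i$. The gradient vanishes at a maximizer, and therefore
\begin{equation}\label{eq:key}
Qb=\rho^2Lb .
\end{equation}
In particular, applying Lemma~\ref{lem:gap} to each coordinate of $b$,
\begin{equation}\label{eq:low}
T=\ip{\hat b}{Q\hat b}\geq\ip b{Qb}=\rho^2\ip b{Lb}\geq\rho^2\lambda\delta^2 .
\end{equation}

Next keep $b$ fixed, take $\xi\in\R^q$, and replace each $u_{ij}$ by $u_{ij}+s(\xi_i-\xi_j)/d_{ij}$. This is admissible for every real $s$. At $s=0$ the derivatives of $p$ satisfy
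\[
\pi_i\dot p_i=(Q\xi)_i,\qquad
\ddot p_i=\sum_{j,k\neq i}\frac{\xi_i-\xi_j}{d_{ij}}\,\frac{\xi_i-\xi_k}{d_{ik}}\int G_{i,jk}\,d\mu .
\]
In particular $\pi\cdot\dot p=0$. The second derivative of $J$ is nonpositive, so Lemma~\ref{lem:der} gives
\[
\pi\cdot\ddot p\leq\ip{Q\xi}{L^+Q\xi}.
\]
Sum this inequality over the $2q$ coordinate vectors $\xi$ of $\hat b$. The left sides add up to $H$. Thus
\[
H\leq\ip{Qb}{L^+Qb}+\eta^2\sum_{l=1}^q\ip{Qe_l}{L^+Qe_l}.
\]
The last sum is at most $C$, since $\|L^+\|\leq q/\lambda$. By \eqref{eq:key}, and because $L^+L$ is the projection onto vectors with sum zero,
\[
\ip{Qb}{L^+Qb}=\rho^2\ip{Qb}{L^+Lb}=\rho^2\ip{Qb}b\leq\rho^2T .
\]
Hence $H\leq\rho^2T+C\eta^2$. Combining this with Lemma~\ref{lem:curv} and \eqref{eq:low}, we find that
\[
(1-\rho^2)\rho^2\lambda\delta^2\leq(1-\rho^2)T\leq C\eta^2+C_\eta\eps .
\]
The left side is a positive constant independent of $\eta$ and $\eps$. Choosing first $\eta$ and then $\eps$ small gives a contradiction. This proves Proposition~\ref{prop:main}.\qed

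\section{Proof of the Characterization}\label{sec:conv}

In Theorem~\ref{thm:conv}, (a) implies (b) by Theorem~\ref{thm:main}, and (b) trivially implies (c). Suppose that a plane $P\subseteq T_{x_0}M$ has curvature $-\sigma<0$. We construct a measure that violates (c). Its potential will be a large multiple of a convex function that is small at three points which are unusually far apart.

Use normal coordinates $x=(x',x'')\in P\oplus P^\perp$ at $x_0$, with Euclidean norm $|\cdot|$. For $\omega\in(0,1)$ and small $r>0$, define
\[
\Omega:=\{|x'|^2+\omega^{-2}|x''|^2\leq4r^2\},\qquad U(x):=\tfrac12|x|^2+\tfrac12|x''|^2 .
\]
The function defining $\Omega$ has positive definite Hessian near $x_0$. So $\Omega$ is convex once $r$ is small enough in terms of $\omega$.

Let $\mathcal R$ be the curvature tensor at $x_0$, with the sign for which $\mathcal R(e,x,x,e)$ has the sign of the sectional curvature. The standard expansion of the Hessian of the squared distance, and the fact that the Christoffel symbols are $O(|x|)$, give for $e=(e',e'')$
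\[
\nabla^2U(e,e)=g(e,e)-\tfrac13\mathcal R(e,x,x,e)+|e''|^2+O\big((|x|^3+|x''|\,|x|)\,|e|^2\big).
\]
On $\Omega$ we have $|x|\leq2r$ and $|x''|\leq2\omega r$. Since $\mathcal R(e',x',x',e')\leq0$, multilinearity gives
\[
\mathcal R(e,x,x,e)\leq C\omega r^2|e|^2+Cr^2|e''|\,|e|,
\]
where now $C$ denotes constants independent of $\omega$ and $r$. The last term is at most $|e''|^2+Cr^4|e|^2$. Therefore
\[
\nabla^2U\geq\Lambda g\ \text{ on }\Omega,\qquad\Lambda:=1-C(\omega r^2+r^3).
\]

Let $y_1,y_2,y_3\in P$ be unit vectors at mutual angles $2\pi/3$, and let $x_i=\exp_{x_0}(ry_i)$. These are interior points of $\Omega$ with $U(x_i)=r^2/2$. The standard expansion of distance in normal coordinates gives, for $i\neq j$,
\[
d(x_i,x_j)^2=r^2|y_i-y_j|^2-\tfrac13\mathcal R(y_i,y_j,y_j,y_i)\,r^4+O(r^5)
=3r^2\Big(1+\frac{\sigma r^2}{12}+O(r^3)\Big).
\]
Put $d_0=\min_{i\neq j}d(x_i,x_j)$. Choosing first $\omega$ and then $r$ small, we obtain $\Lambda d_0^2>3r^2$. By continuity there are small balls $A_i\subseteq\Omega$ around the $x_i$ and numbers $d_1,U_1>0$ such that
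\[
d(A_i,A_j)\geq d_1\ \ (i\neq j),\qquad U\leq U_1\text{ on each }A_i,\qquad\Lambda d_1^2>6U_1 .
\]

Now let $\mu_t$ be the probability measure on $\Omega$ with density proportional to $e^{-tU}$, and let $t\to\infty$. Since $\Ric$ is bounded on $\Omega$, the measure $\mu_t$ is $K_t$-convex with $K_t=\Lambda t-O(1)$. Since $U\geq0$,
\[
\mu_t(A_i)\geq\kappa_t:=e^{-tU_1}\min_j\vol(A_j)/\vol(\Omega).
\]
Lemma~\ref{lem:rad} with $q=3$ gives $s_3(\kappa_t)^2\leq6\log(1/\kappa_t)=6U_1t+O(1)$. On the other hand,
\[
K_t\Sep_3(\mu_t;\kappa_t)^2\geq\Lambda d_1^2\,t-O(1).
\]
So \eqref{eq:sep} fails for large $t$, and Theorem~\ref{thm:conv} is proved.\qed

\section{Proofs for Ricci Curvature Bounds}\label{sec:ric}

\begin{proof}[Proof of Theorem~\ref{thm:ric}(a)]
Rescale so that $K=1$. If $q$ sets of measure at least $\kappa$ have mutual distances at least $s>0$, their open $s/2$-neighborhoods are disjoint. One of these has measure at most $1/q$, so (T2) gives
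\begin{equation}\label{eq:triv}
s\leq2\big(\Phi^{-1}(1/q)-\Phi^{-1}(\kappa)\big).
\end{equation}
By Lemma~\ref{lem:rad} the right side is at most $2R=\sqrt{2-2/q}\;s_q(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ric}(b)]
By Lemma~\ref{lem:rad}, $\sqrt{2-2/q}\;s_q(\kappa)\leq2\sqrt{2\log(1/\kappa)}$. It is therefore enough to find, for each $C'<1$, an example with
\begin{equation}\label{eq:goal}
\Sep_q(\mu;\kappa)>2C'\sqrt{2\log(1/\kappa)} .
\end{equation}
Our examples approximate a hyperbolic plane of small curvature carrying a Gaussian weight.

Fix $a\in(0,1)$ and a large integer $n$. For $0\leq r\leq\pi\sqrt n/2$ set
\[
y(r):=\sqrt n\,\sin(r/\sqrt n),\qquad\alpha(r):=\frac{\sinh(a\,y(r))}a,\qquad\beta(r):=\sqrt n\,\cos(r/\sqrt n),
\]
and consider the doubly warped product
\[
g=dr^2+\alpha(r)^2\,d\vartheta^2+\beta(r)^2\,g_{S^n},\qquad\vartheta\in\R/2\pi\mathbb Z,
\]
where $g_{S^n}$ is the unit round metric. At $r=0$ the function $\alpha$ is odd with derivative $1$, and $\beta$ is even and positive. At the other endpoint $\alpha$ is even and positive, and $\beta$ is odd with derivative $-1$. Hence $g$ is a smooth metric on $S^{n+2}$. The eigenvalues of its Ricci tensor are (see \cite{Petersen} for both facts)
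\[
-\frac{\alpha''}\alpha-n\frac{\beta''}\beta,\qquad
-\frac{\alpha''}\alpha-n\frac{\alpha'\beta'}{\alpha\beta},\qquad
-\frac{\beta''}\beta+(n-1)\frac{1-(\beta')^2}{\beta^2}-\frac{\alpha'\beta'}{\alpha\beta}.
\]
Direct computation gives
\begin{gather*}
-\frac{\beta''}\beta=\frac{1-(\beta')^2}{\beta^2}=\frac1n,\qquad
-n\frac{\alpha'\beta'}{\alpha\beta}=ay\coth(ay)\geq1,\\
\frac{\alpha''}\alpha=a^2(y')^2-\frac{ay\coth(ay)}n\leq a^2 .
\end{gather*}
Thus $\Ric\geq(1-a^2)g$.

Take $t>1$ so large that $\pi\sinh(a\sqrt t)/(aq)>2t$, and then take $n$ large in terms of $t$. For $1\leq j\leq q$ let
\[
A_j:=\{t\leq r\leq t+1,\ |\vartheta-2\pi j/q|\leq\pi/(2q)\}.
\]
Consider a curve joining two of these sets. If it enters $\{r\leq\sqrt t\}$, its length is at least $2(t-\sqrt t)$. Otherwise, since $\alpha$ is increasing and $\vartheta$ must change by at least $\pi/q$, its length is at least $\pi\alpha(\sqrt t)/q$, which exceeds $2t$ for large $n$. So the sets have mutual distances at least $2(t-\sqrt t)$.

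Under the normalized volume $\mu$, the angle $\vartheta$ is uniform and independent of $r$, and $r$ has density proportional to $\alpha(r)\cos^n(r/\sqrt n)$. This function is bounded by $a^{-1}\sinh(ar)e^{-r^2/2}$ and converges to it as $n\to\infty$. By dominated convergence, for large $n$,
\[
\mu(A_j)\geq\kappa:=c_{a,q}\,e^{-(t+1)^2/2},
\]
where $c_{a,q}>0$ does not depend on $t$. Hence $\sqrt{2\log(1/\kappa)}=t+O(1)$ as $t\to\infty$.

Finally replace $g$ by $(1-a^2)g$. The new metric has Ricci curvature at least one, and
\[
\Sep_q(\mu;\kappa)\geq2\sqrt{1-a^2}\,(t-\sqrt t).
\]
Choosing $a$ small, then $t$ large, and then $n$ large gives \eqref{eq:goal}.
\end{proof}

\end{document}
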